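\documentclass[aps,prl,twocolumn,showpacs]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\av}[1]{\left\langle #1\right\rangle}

\begin{document}

\title{Exact Dynamical Scaling Exponents of Electrons in Quasiperiodic Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how wave packets spread in the critical Harper model with a frequency of bounded type and in all linearly repetitive chains, including the Fibonacci chain at any strength. We prove that the site- and time-averaged moment of every order $p>0$ grows with the exponent $\beta_p=D_{1-p}$, where $D_q$ is the generalized dimension of the density of states. For the Harper model, golden mean included, we deduce that the root mean square displacement is $r(t)=t^{1/2+o(1)}$. For the Fibonacci chain with site energies $\pm u$, $\beta=\beta_2$ vanishes as $0.89/\ln u$, while the correlation dimension $D_2^\psi$ of the eigenstates stays above a positive constant. The proposed equality $\beta=D_2^\psi/d$ thus fails for Fibonacci lattices of every dimension $d$, where the exact relation is $\beta=D_{-1}$.
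\end{abstract}

\pacs{71.23.Ft, 72.15.Rn, 05.60.Gg, 05.45.Df}

\maketitle

An electron released from one site of a quasiperiodic lattice need not escape ballistically, as in a crystal, or stay trapped, as in a random chain. Simulations of the Harper model and the Fibonacci chain give a root mean square displacement $r(t)\sim t^\beta$ with $0<\beta<1$ \cite{AH}. More generally, the $p$th moment of the displacement grows as $t^{p\beta_p}$, with $\beta_2=\beta$. Both the spectra and the eigenstates of these models are multifractal, and it is an old question which of the two fixes the exponents.

Both answers have been proposed. Pi\'echon \cite{P} and Mantica \cite{M} argued heuristically that $\beta_p$ equals the spectral dimension $D_{1-p}$. Zhong {\it et al.} \cite{Z} concluded from simulations that $\beta$ equals the correlation dimension $D_2^\psi$ of the eigenstates, and that $\beta=D_2^\psi/d$ in $d$-dimensional Fibonacci lattices. Rigorous work has given general lower bounds \cite{G,BGT} and bounds for Jacobi matrices built from Julia sets \cite{JUL}. For the critical Harper model, Bellissard, Guarneri, and Schulz-Baldes proved $\beta_p\ge D_{1-p}$ for $0<p<1$ \cite{BGS}. Li and You recently proved $\beta=1/2$ for almost every frequency \cite{LY}, but their lower bound needs large partial quotients and excludes the golden mean. For the Fibonacci chain the exponent is known exactly in the limit $p\to\infty$ \cite{DT,DGY}, as it is for typical Sturmian chains at strong coupling \cite{Cao}. To our knowledge, no exponent of finite order has been determined for either model of Ref.~\cite{Z}.

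In this Letter we obtain the exponents of all orders for both. First, we prove $\beta_p=D_{1-p}$ for every $p>0$, in a class of chains that also contains all primitive substitution chains. Second, we prove $\beta=1/2$ for the critical Harper model at every frequency of bounded type. Third, we show that $\beta<D_2^\psi/d$ for strongly modulated Fibonacci lattices. The main tool is a lower bound on the transmission across a bond in terms of the density of states alone.

We consider $H=\sum_n\epsilon_n|n\rangle\langle n|+\sum_n(|n\rangle\langle n+1|+{\rm H.c.})$ on the infinite chain, with site energies of one of two kinds. A {\it window} is a set of consecutive sites.

(A) The sequence $\epsilon_n$ takes finitely many values and is linearly repetitive: for some integer $K_0$, each of its words of length $L$ occurs in every window of $K_0L$ sites. The Fibonacci, Thue-Morse, period-doubling, and Rudin-Shapiro sequences are examples. The sequences having the same words form a family with a unique shift-invariant probability measure \cite{Du}.

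(B) $\epsilon_n=2\lambda\cos2\pi(\theta+n\sigma)$, where $\sigma$ is an irrational of bounded type, i.e., with bounded partial quotients. The family is labeled by $\theta$, and the critical Harper model has $\lambda=1$.

In both cases the average $\av{\cdot}$ over the family equals the average over initial sites. Let $P_t(n)=\av{|\langle n|e^{-iHt}|0\rangle|^2}$, $r(t)^2=\sum_nn^2P_t(n)$, and
\begin{equation}
M_p(T)=\frac2T\int_0^\infty e^{-2t/T}\sum_n|n|^pP_t(n)\,dt .
\end{equation}
Let $\nu$ be the density of states measure, whose support is the spectrum $\Sigma$. With $\eta=1/T$, put
\begin{equation}
I_p=\int\nu([E-\eta,E+\eta])^{-p}\,d\nu(E).
\end{equation}
The exponents $\beta_p^\pm$ and the generalized dimensions $D_{1-p}^\pm$ are the upper and lower limits of $\ln M_p/(p\ln T)$ and $\ln I_p/(p\ln T)$ as $T\to\infty$.

For $z=E+i\eta$, the Lyapunov exponent is $\gamma(z)=\int\ln|z-x|\,d\nu(x)$ by the Thouless formula. We write
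\[
\rho(z)=\eta\,\partial_\eta\gamma=\int\frac{\eta^2\,d\nu(x)}{|x-z|^2},
\]
so that $d\nu_\eta=\rho\,dE/(\pi\eta)$ is the Lorentzian broadening of $\nu$. Let $\{x_i\}$ be a maximal $\eta$-separated subset of $\Sigma$, let $\gamma_i=\gamma(x_i+i\eta)$, and define
\[
Z_p=\int\gamma(E+i\eta)^{-p}d\nu_\eta(E),\qquad W_p=\sum_i\gamma_i^{1-p}.
\]
Below, $T$ is large, $c$ and $C$ are positive constants depending only on the model and on $p$, and $\asymp$ means equality up to such factors.

Our first result is that, in classes (A) and (B) and for every $p>0$,
\begin{equation}
e^{-C\sqrt{\ln T}}Z_p\le M_p(T)\le C(\ln T)^pZ_p .
\label{main}
\end{equation}
In class (A), and in class (B) at $\lambda=1$, we also have
\begin{equation}
c(\ln T)^{-2p}I_p\le Z_p\le CW_p,\quad W_p\le C(\ln T)^2I_p ,
\label{ZWI}
\end{equation}
and therefore
\begin{equation}
\beta_p^\pm=D_{1-p}^\pm .
\label{beta}
\end{equation}
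Physically, an electron of energy $E$ reaches in time $T$ the length at which the level spacing near $E$ equals $1/T$. Since $W_1$ counts the points $x_i$, $\beta_1^\pm$ are the upper and lower box dimensions of $\Sigma$.

We start the proof with some standard facts. The function $\gamma$ is positive and harmonic off $\Sigma$, so it obeys Harnack's inequality. It increases with $\eta$, while $\gamma/\eta$ does not, whence $\rho\le\gamma$. Also $\rho\le1$, and $c\eta\le\gamma\le C$ for $\eta\le1$ and $|E|\le E_0=\|H\|+3$. Let $G=(H-z)^{-1}$ and $g_n(z)=\eta^2\av{|G(0,n)|^2}=g_{-n}(z)$. Then $\sum_ng_n=\rho$, and Parseval's identity gives
\begin{equation}
M_p(T)=\int\frac{dE}{\pi\eta}\sum_n|n|^pg_n(E+i\eta),\qquad\eta=1/T.
\label{pars}
\end{equation}

For now let $\eta>0$ be arbitrary. Write $G(m,n)=f_-(m)f_+(n)$ for $m\le n$, where $f_\pm$ solve $Hf=zf$ and decay at $\pm\infty$. Set
\[
Q_-(n)=\eta\sum_{m\le n}|f_-(m)|^2,\quad Q_+(n)=\eta\sum_{m>n}|f_+(m)|^2,
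\]
and $\tau_n=Q_-(n)Q_+(n)$. The transmission $4\tau_n$ is the squared norm of a rank-one off-diagonal block of the unitary operator $1+2i\eta G$. Hence
\begin{equation}
\tau_n\le\tfrac14,\qquad\sum_n|n|g_n=2\av{\tau_0}\le\tfrac12 ,
\label{tau}
\end{equation}
where the equality counts the pairs of sites separated by a given bond.

The function $s(m,n)=f_-(m)f_+(n)-f_+(m)f_-(n)$ is the solution with $s(m,m)=0$ and $s(m,m+1)=1$. It is a polynomial in the site energies between $m$ and $n$. To a window $\Lambda$ we assign
\begin{equation}
F(\Lambda)=\eta^2\sum_{m<n\ {\rm in}\ \Lambda}|s(m,n)|^2=\det\Gamma_\Lambda .
\end{equation}
Here $\Gamma_\Lambda^{jk}=\eta\sum_{n\in\Lambda}\overline{f_j(n)}f_k(n)$ with $j,k=\pm$, and the second equality is the Cauchy-Binet formula. This is a complex-energy version of the quantity that sets the length scale in Refs.~\cite{JL,KKL}. It increases with $\Lambda$, and it satisfies three inequalities:
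\begin{align}
Q_+(m)&\ge[1+4F((m,n])]\,Q_+(n),\label{F1}\\
\tau_0&\ge\frac{F((-L,0])\,F((0,L])}{F((-L,L])}\quad(L\ge2),\label{F2}\\
\av{F(\Lambda)}&\ge\rho|\Lambda|-\tfrac32 .\label{F3}
\end{align}

For (\ref{F1}), note that $F\le\Gamma^{--}\Gamma^{++}\le Q_-(n)[Q_+(m)-Q_+(n)]$ and $Q_-(n)\le1/[4Q_+(n)]$.

For (\ref{F2}), let $\Gamma$ and $\Gamma'$ belong to $(-L,0]$ and $(0,L]$, and let $0<k_1\le k_2$ be the eigenvalues of $\Gamma^{-1}\Gamma'$. From $\det\Gamma'=k_1k_2\det\Gamma$ and $\det(\Gamma+\Gamma')\ge k_2\det\Gamma$ we get $k_1\ge\det\Gamma'/\det(\Gamma+\Gamma')$. Since $\Gamma'\ge k_1\Gamma$, we have $\tau_0\ge\Gamma^{--}\Gamma'^{++}\ge k_1\Gamma^{--}\Gamma^{++}\ge k_1\det\Gamma$.

For (\ref{F3}), observe that $G(m,n)-f_+(m)f_-(n)$ equals $s(m,n)$ for $m<n$ and vanishes otherwise. The restriction of $\eta G$ to $\Lambda$ thus lies within Hilbert-Schmidt distance $\sqrt F$ of a rank-one matrix. Its largest singular value is at most 1, and the squares of the others sum to at most $F$. Each end of $\Lambda$ adds at most $1/4$ by (\ref{tau}), so $\eta^2\sum_{m\in\Lambda}\sum_n|G(m,n)|^2\le F+3/2$. Averaging gives (\ref{F3}).

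The structure of the chain enters (\ref{main}) through one property. There is an integer $K$, independent of $z$ and $L$, such that
\begin{equation}
\inf_{|\Lambda|=KL}F(\Lambda)\ge\tfrac12\sup_{|\Lambda|=L}F(\Lambda),
\label{unif}
\end{equation}
where $\Lambda$ ranges over the windows of all chains in the family. In class (A) this holds with $K=K_0$. In class (B) we use a degree argument, as in Ref.~\cite{DT}. The function $F((0,L])$ is a nonnegative trigonometric polynomial in $\theta$ of degree at most $2L$. By Bernstein's inequality it is at least half its maximum on an arc of length $1/(4\pi L)$. For $\sigma$ of bounded type, any $CL$ consecutive points $\theta+n\sigma$ meet this arc, which proves (\ref{unif}).

Two estimates follow for $|E|\le E_0$ and $\eta\le1$:
\begin{align}
|G(m,n)|&\le C\eta^{-2}e^{-\gamma|m-n|/K},\label{decay}\\
\av{\tau_0}&\ge e^{-20K\gamma/\rho}.\label{trans}
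\end{align}
By subadditivity, some transfer matrix over $L$ sites has norm at least $e^{\gamma L}$. Its entries are values of $\pm s$ in a window of $L+2$ sites. So (\ref{unif}) gives $F\ge\eta^2e^{2\gamma L}/2$ on every window of $K(L+2)$ sites. For $m<n$, (\ref{tau}) and (\ref{F1}) give
\[
\eta^2|G(m,n)|^2\le Q_-(m)Q_+(n-1)\le\frac1{16F((m,n-1])}.
\]
This proves (\ref{decay}) for $n-m>3K$, and $\|G\|\le1/\eta$ covers shorter distances.

To prove (\ref{trans}), apply (\ref{F3}) with $|\Lambda|=\lceil4/\rho\rceil$. By (\ref{unif}), $F\ge1$ on every window of $L=K\lceil4/\rho\rceil\le5K/\rho$ sites. The increments of $\ln Q_+$ are stationary with mean $-2\gamma$, because $f_+$ decays at the rate $\gamma$. Hence (\ref{F1}) gives $\av{\ln F((-L,L])}\le4\gamma L$. Now (\ref{F2}) and Jensen's inequality give $\av{\tau_0}\ge e^{-4\gamma L}$, as required.

From here on $\eta=1/T$. For $|{\rm Re}\,z|\le E_0$ and $\eta\le{\rm Im}\,z\le1$, let $\ell(z)=\lceil C_1\ln T/\gamma(z)\rceil$. Since $\gamma\ge c/T$, we can fix $C_1$ so that
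\begin{equation}
\sum_{k\ge\ell}k^{p+2}e^{-\gamma k/K}\le T^{-10}.
\label{tail}
\end{equation}
Then (\ref{decay}) gives $\sum_n|n|^pg_n\le\ell^p\rho+T^{-2}$. The energies $|E|>E_0$ contribute $O(\eta)$ to (\ref{pars}), by the Neumann series for $G$. They also contribute $O(\eta)$ to $Z_p$, whereas $Z_p\ge c$. The upper bound in (\ref{main}) follows.

The lower bound needs more care, because $\gamma/\rho$ may be large at height $\eta$. We apply (\ref{trans}) at a greater height, that is, at an earlier time, and show that the spreading persists. Put $S=\sqrt{\ln T}$ and $a=e^{-20KS}$. The interval $[-E_0,E_0]$ splits into $O(\ln T)$ sets $\Omega$, on each of which $\xi\le1/\gamma(E+i\eta)<2\xi$ for some $\xi\ge c$. It suffices to prove
\begin{equation}
M_p(T)\ge e^{-CS}\xi^p\,\nu_\eta(\Omega).
\label{level}
\end{equation}
Let $L=\lceil2C_1\xi\ln T\rceil$ and $X(z)=\sum_n\min(|n|,L)\,g_n(z)$. For $E\in\Omega$, let $y$ be the smallest height in $[\eta,1]$ at which $\rho\ge\gamma/S$. It exists because $y=1$ qualifies for large $T$. Between $\eta$ and $y$ the logarithmic derivative $\rho/\gamma$ of $\gamma$ is below $1/S$, so
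\[
1/(2\xi)\le\gamma(E+iy)\le e^S/\xi .
\]
Thus $L\ge\ell(E+iy)$, and (\ref{tau}) and (\ref{decay})--(\ref{tail}) give $X(E+iy)\ge2a-T^{-2}\ge a$.

To return to height $\eta$, let $\chi$ project on $(0,L]$ and let $\mathsf P$ be the spectral resolution of $H$. The measure $\Pi(dx,dx')=\frac12\av{{\rm tr}\,\chi\mathsf P(dx)\chi\mathsf P(dx')}$ is positive and symmetric. For any $z=E'+iv$ with $v>0$,
\[
X(z)=\frac{v^2}2\av{\|[\chi,G]\|_{\rm HS}^2}=\int\frac{v^2(x-x')^2\,d\Pi}{|x-z|^2|x'-z|^2}.
\]
Define the measure
\[
\kappa_v(dx)=\int_{x'}\frac{(x-x')^2}{(x-x')^2+4v^2}\,\Pi(dx,dx'),
\]
which grows as $v$ decreases. Then
\begin{equation}
\tfrac14\kappa_v([E'-v,E'+v])\le X(z)\le4\int\frac{v^2\,\kappa_v(dx)}{|x-z|^2}.
\label{kappa}
\end{equation}
The left inequality holds because $|x-E'|\le v$ implies $|x-z|^2\le2v^2$ and $|x'-z|^2\le2(x-x')^2+4v^2$. The right one follows from $(x-x')^2+4v^2\le2|x-z|^2+2|x'-z|^2$.

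Since $X\le1/2$, $\kappa_y$ gives mass at most 2 to any interval of length $2y$. At $z=E+iy$, the region $|x-E|>48y/a$ therefore contributes at most $4\sum_{j\ge0}(48/a+2j)^{-2}\le a/8$ to the integral in (\ref{kappa}). That integral is at least $a/4$. The region $|x-E|\le48y/a$ must then have mass at least $a/8$ under $\kappa_y$, and hence under $\kappa_\eta$. Let $J=[E-49y/a,E+49y/a]$ and $P_J(n)=\int_Jg_n(E'+i\eta)\,dE'/(\pi\eta)$. Integrating the left inequality of (\ref{kappa}) over $J$ at $v=\eta$ gives
\begin{equation}
\sum_n\min(|n|,L)P_J(n)\ge a/(16\pi).
\label{PJ}
\end{equation}

For $h\ge y$, the semigroup property of Lorentzians gives
\begin{align*}
\nu_\eta([E-h,E+h])&\le2\rho(E+ih+i\eta)\\
&\le4(h/y)\,\gamma(E+iy).
\end{align*}
The fivefold dilation of $J$ thus has $\nu_\eta$-mass at most $b=980e^S/(a\xi)$. In particular $\sum_nP_J(n)\le b$. The sites with $|n|<a/(32\pi b)$ contribute at most $a/(32\pi)$ to (\ref{PJ}), so the other sites have $P_J$-mass at least $a/(32\pi L)$. By Vitali's covering lemma we can select disjoint intervals $J$ whose fivefold dilations cover $\Omega$. There are at least $\nu_\eta(\Omega)/b$ of them. Adding their contributions to (\ref{pars}), we find
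\[
M_p(T)\ge\Big(\frac a{32\pi b}\Big)^p\frac a{32\pi Lb}\,\nu_\eta(\Omega).
\]
This implies (\ref{level}) and completes the proof of (\ref{main}).

To prove (\ref{ZWI}) for the critical Harper model we need its self-duality. Write $H=U+U^\dagger+V+V^\dagger$ with $U|n\rangle=|n+1\rangle$ and $V|n\rangle=e^{-2\pi i(\theta+n\sigma)}|n\rangle$, so that $UV=e^{2\pi i\sigma}VU$. For irrational $\sigma$, all pairs of unitaries obeying this relation generate the same $C^*$-algebra. In the expansion $G=\sum c_{jk}U^jV^k$, the $c_{jk}$ are the Fourier coefficients of $G(j,0)$ in $\theta$. The rotation $(U,V)\mapsto(V,U^\dagger)$ fixes $H$ \cite{BGS}, so $|c_{jk}|=|c_{-k,j}|$. Hence (\ref{decay}) gives
\begin{equation}
|c_{jk}|\le C\eta^{-2}e^{-\gamma\max(|j|,|k|)/K}.
\label{dual}
\end{equation}

We now show that, in class (A) and in the critical Harper model, every $E\in\Sigma$ satisfies
\begin{equation}
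\frac{c\,\gamma(E+i\eta)}{(\ln T)^2}\le\nu([E-\eta,E+\eta])\le2\gamma(E+i\eta).
\label{count}
\end{equation}
The right inequality follows from $\nu([E-\eta,E+\eta])\le2\rho$. For the left one, consider $A=\eta\,{\rm Im}\,G$, a positive operator of norm 1 with $\av{A(n,n)}=\rho$. Cut the chain into blocks of $\ell$ sites. By positivity, the block-tridiagonal part of $A$ has norm at most three times the supremum of the traces of the diagonal blocks. The remainder has norm below $1/4$ by (\ref{decay}) and (\ref{tail}). Hence $Y=\sum_{n=1}^\ell A(n,n)\ge1/5$ for some chain of the family.

In class (A), the resolvent identity with (\ref{decay}) and (\ref{tail}) shows that $Y\ge1/10$ for every chain agreeing with this one on $(-\ell,2\ell]$. In the Harper model, (\ref{dual}) shows that $Y(\theta)$ is within $1/100$ of a real trigonometric polynomial of degree $\ell$. Bernstein's inequality then gives $Y\ge1/20$ on an arc of length $c/\ell$. In both cases every window of $C\ell$ sites has $\sum A(n,n)\ge1/20$, and so $\rho\ge c\gamma/\ln T$. The Lorentzian tails are removed by
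\begin{align*}
\rho(E+i\eta)-\nu([E-k\eta,E+k\eta])&\le2k^{-2}\rho(E+ik\eta)\\
&\le2\gamma(E+i\eta)/k ,
\end{align*}
valid for $k\ge1$. Take $k=C\ln T$ and use $\gamma(E+i\eta)\ge\gamma(E+ik\eta)/k$. Renaming $k\eta$ as $\eta$ gives (\ref{count}).

Harnack's inequality gives $Z_p\ge c\int\gamma(x+i\eta)^{-p}d\nu(x)$, which with (\ref{count}) is the first inequality of (\ref{ZWI}). The same two tools show that $[x_i-\eta,x_i+\eta]$ contributes at least $c\gamma_i^{1-p}/(\ln T)^2$ to $I_p$. These intervals have bounded overlap, so the third inequality follows.

For the second, let $x_i$ be the point nearest to $E$ and let $h=|E-x_i|$. We claim that at $E+i\eta$
\[
\rho\gamma^{-p}\le C\gamma_i^{1-p}(1+h/\eta)^{-1-\min(p,1)}.
\]
For $h\le2\eta$ this follows from $\rho\le\gamma\asymp\gamma_i$. For $h>2\eta$ we have ${\rm dist}(E,\Sigma)\ge h/2$. Then $\rho(E+i\eta)\le5(\eta/h)^2\gamma(E+ih)$, and Harnack's inequality gives $\gamma(E+i\eta)\asymp\gamma(E+ih)\asymp\gamma(x_i+ih)$. The last quantity lies between $\gamma_i$ and $(h/\eta)\gamma_i$, which proves the claim. Integration over $E$ gives $Z_p\le CW_p$. This establishes (\ref{ZWI}) and (\ref{beta}).

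We next evaluate $\beta$ for the critical Harper model. Our second result is that, for every $\sigma$ of bounded type and all large $t$,
\begin{equation}
t\,e^{-C\sqrt{\ln t}}\le r(t)^2\le Ct\ln t ,
\label{harper}
\end{equation}
without time averaging. By (\ref{beta}), this also gives $D_{-1}^\pm=1/2$. The upper bound is due to Li and You. Their Theorem 1.2 \cite{LY} states that $r(t)^2\le Ct[1+\sum_{q_n\le Ct}(q_{n+1}/q_n)^2]$ for $t\ge2$, where $q_n$ are the continued-fraction denominators of $\sigma$.

For the lower bound we use the chiral gauge \cite{BJK}. Let $\tilde H_x$ have zero site energies and hopping $2\sin\pi(x+n\sigma)$ between sites $n-1$ and $n$. Then $\tilde H_x=U_x+V_x+{\rm H.c.}$, where
\begin{align*}
U_x|n-1\rangle&=-ie^{i\pi(x+n\sigma)}|n\rangle,\\
V_x|n-1\rangle&=ie^{-i\pi(x+n\sigma)}|n\rangle
\end{align*}
obey the same relation as $U$ and $V$. So $\tilde H_x$ has spectrum $\Sigma$ and resolvent $\tilde G_x=\sum c_{jk}e^{i\pi(j-k)x}U_0^jV_0^k$. By (\ref{dual}) and (\ref{tail}), the terms with $\max(|j|,|k|)>\ell$ contribute at most 1 to the norms of $\tilde G_x$ and $\partial_x\tilde G_x$. Bernstein's inequality for the remaining sum gives
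\begin{equation}
\|\partial_x\tilde G_x\|\le C\ell/\eta .
\label{bern}
\end{equation}

At $x=0$ the bond $(-1,0)$ vanishes, and the two half chains are mirror images up to a change of signs. The states $|0\rangle$ and $|{-1}\rangle$ therefore have the same spectral measure $\mu$. As in Ref.~\cite{LY}, we use the fact that $\partial_x\tilde H_x$ joins the halves through a single matrix element, equal to $2\pi$. The block of $\partial_x\tilde G_x=-\tilde G_x(\partial_x\tilde H_x)\tilde G_x$ between the halves is thus $-2\pi\tilde G_0|0\rangle\langle-1|\tilde G_0$. Its norm is $2\pi\int|E'-z|^{-2}d\mu(E')$. Comparison with (\ref{bern}) at $z=x_i+i\eta$ yields
\[
\mu([x_i-\eta,x_i+\eta])\le C\eta\ln T/\gamma_i .
\]
These intervals cover $\Sigma$ and $\mu(\Sigma)=1$, so $W_2\ge cT/\ln T$. By (\ref{main}) and (\ref{ZWI}), $M_2(T)\ge Te^{-C\sqrt{\ln T}}$.

To remove the time average, write $r(t)^2=2\int\omega^{-2}(1-\cos\omega t)\,d\varsigma(\omega)$, where $\varsigma\ge0$ is the spectral measure of the velocity autocorrelation (cf.\ Ref.~\cite{LY}). Then $M_2(T)=2\int(\omega^2+4T^{-2})^{-1}d\varsigma$. Splitting this integral at $|\omega|=1/t$ gives
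\[
M_2(T)\le C(T/t)^2r(t)^2+5M_2(t).
\]
Choose $T=te^{C'\sqrt{\ln t}}$ with $C'$ large. Since $M_2(t)\le Ct\ln t$, the last term is less than half of the left side, and (\ref{harper}) follows.

Equation (\ref{beta}) also turns known spectral results into transport exponents. The Thue-Morse spectrum has Hausdorff dimension 1 at every coupling \cite{LL}. Since $\beta_p^\pm$ is nondecreasing in $p$ and at most 1, that chain has $\beta_p^\pm=1$ for all $p\ge1$.

For the Fibonacci chain with $\epsilon_n=\pm u$ and any $u>0$, $\Sigma$ is a dynamically defined Cantor set generated by the trace map. The measure $\nu$ corresponds to the measure of maximal entropy, and this entropy is $\ln\varphi$ with $\varphi=(1+\sqrt5)/2$ \cite{DG,DGY}. A cylinder of depth $k$ thus has weight $\asymp\varphi^{-k}$, and $I_p\asymp\sum\varphi^{(p-1)k}$, summed over the cylinders of length about $\eta$. The standard analysis of such sums \cite{PW} shows that $\beta_p^+=\beta_p^-=\beta_p$ is the solution of
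\begin{equation}
\mathcal P(p\beta_p)=(1-p)\ln\varphi .
\label{pressure}
\end{equation}
Here $\mathcal P(s)$ is the topological pressure of $-s$ times the logarithm of the unstable derivative of the trace map.

Our third result compares these exponents with $D_2^\psi$, and does not use (\ref{pressure}). Take any $N$-site segment of the Fibonacci chain, with open or periodic ends, and any orthonormal eigenbasis $\psi_m$. Divide it into boxes of $wN$ sites, the last possibly shorter, and let $p_k(\psi)$ be the weight of $\psi$ in box $k$. Reference~\cite{Z} defines $D_2^\psi$ by $R(w)=N^{-1}\sum_{m,k}p_k(\psi_m)^2\sim w^{D_2^\psi}$. We prove that
\begin{gather}
\frac{c_p}{\ln(4u+22)}\le\beta_p^\pm\le\frac{c_p}{\ln(2u-5)}\quad(u\ge4),\label{strong}\\
R(w)\le C_0w^{d_0}\quad(u>0),\label{R}
\end{gather}
where $C_0$ and $d_0>0$ are absolute constants and
\[
c_p=\frac1p\ln\Big[\varphi^{2p-2}\Big(1+\sqrt{1+\varphi^{1-p}}\Big)\Big].
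\]
Thus $\beta\ln u\to c_2\approx0.89$ as $u\to\infty$, while $D_2^\psi\ge d_0$. As a check, $c_1=\ln(1+\sqrt2)$ and $c_\infty=2\ln\varphi$ are the known constants for the dimension of $\Sigma$ \cite{DEGT} and for the front of the wave packet \cite{DT}.

For (\ref{strong}) we use the following facts, valid for $u\ge4$ \cite{KKL,DEGT}. The bands of the periodic approximants are of types A and B and form two nested trees. A type-A band of order $k$ has one child, of type B and order $k+2$. A type-B band has three disjoint children: one of type A and order $k+1$, and two of type B and order $k+2$. The bands of generation $j$ are disjoint and cover $\Sigma$. By the derivative bounds of Ref.~\cite{DEGT}, their widths lie between $c(4u+22)^{-j}$ and $C(2u-5)^{-j}$.

Under these rules a band $B$ of order $k$ has $\asymp\varphi^{n-k}$ descendants of large order $n$. Each holds a fraction $\asymp\varphi^{-n}$ of the states of its approximant, so $\nu(B)\asymp\varphi^{-k}$. Let $\Xi_j=\sum\nu(B)^{1-p}$, summed over generation $j$. Then $\Xi_j\asymp e^{jpc_p}$, because $e^{pc_p}$ is the leading eigenvalue of $\left(\begin{smallmatrix}0&x^2\\x&2x^2\end{smallmatrix}\right)$ with $x=\varphi^{p-1}$.

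If $\eta\ge C(2u-5)^{-j}$, then $[E-\eta,E+\eta]$ contains the generation-$j$ band of $E$, so $I_p\le\Xi_j$. Conversely, each band $B$ has a grandchild $B'$ flanked by two others, and $\nu(B')\ge c\,\nu(B)$. If $\eta\le c(4u+22)^{-j}$, the $\eta$-neighborhood of $B'$ lies in $B$, so $I_p\ge c\,\Xi_j$. These two bounds and (\ref{beta}) prove (\ref{strong}).

For (\ref{R}) we apply Gordon's repetition argument \cite{Go} on all scales, in the spirit of Ref.~\cite{DKL}. Suppose that $\epsilon_n$ has period $q\ge l$ on the sites $1,\dots,3q+2l$, and let $\Delta\subset(q,q+2l]$ be a window of $l$ sites. For an eigenstate $\psi$ and $n\in\Delta$, put $\phi_j=\psi(n+jq)$. The Cayley-Hamilton theorem gives $\phi_{j+1}+\phi_{j-1}=x\phi_j$ for $j=0,1$, where $x$ is the trace of the transfer matrix over one period. Eliminating $x$ gives $\phi_0^2=\phi_1^2+\phi_1\phi_{-1}-\phi_0\phi_2$, and hence
\[
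|\phi_0|^2\le3\big(|\phi_{-1}|^2+|\phi_1|^2+|\phi_2|^2\big).
\]
So $\Delta$ holds at most $3/4$ of the weight of $\psi$ on these sites, whatever the energy and the value of $u$.

Such repetitions exist for every $l$. Let $\mathsf w_{k+1}=\mathsf w_k\mathsf w_{k-1}$ be the Fibonacci words. The word $\mathsf w_k\mathsf w_k\mathsf w_{k-1}\mathsf w_k$ occurs in $\mathsf w_{k+4}$, and $\mathsf w_{k-1}\mathsf w_k$ differs from $\mathsf w_k\mathsf w_{k-1}$ only in its last two letters. This gives a word of period $q=|\mathsf w_k|$ and length $3q+|\mathsf w_{k-1}|-2$. For the least $k$ with $|\mathsf w_{k-1}|\ge2l+2$, its length is $O(l)$. By linear repetitivity it occurs in every window of $K'l$ sites, for an absolute integer $K'\ge2$. If such a window is cut into $K'$ equal blocks, one of them can serve as $\Delta$. We mark that block.

Now group the boxes, $K'$ at a time, into larger blocks, and repeat this for $j$ levels, marking one member of each group. If box $k$ and its ancestors carry $n_k$ marks, then $p_k(\psi_m)\le(3/4)^{n_k}$ for all $m$. The mean of this bound over a complete top-level block is $[1-1/(4K')]^j$. The sites outside complete top-level blocks make up a fraction at most $K'^jw$. By completeness of the basis, $\sum_mp_k(\psi_m)$ is the number of sites in box $k$. Therefore
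\[
R(w)\le[1-1/(4K')]^j+K'^jw .
\]
The choice $j=\lfloor\ln(1/w)/(2\ln K')\rfloor$ proves (\ref{R}) with $d_0=1/(8K'\ln K')$.

These conclusions extend to the separable $d$-dimensional Fibonacci lattices used as tests in Ref.~\cite{Z}. The evolution factorizes, so $r(t)^2$ is $d$ times that of the chain, and $\beta$ equals $D_{-1}$ of the chain. For the product eigenstates, $R(w)$ is the $d$th power of that of the chain, so $D_2^\psi/d\ge d_0$. Hence $\beta<D_2^\psi/d$ for all sufficiently large $u$, and the ratio of the two sides tends to zero. This remains true if one averages $r$ rather than $r^2$ over initial sites, since by Jensen's inequality that cannot increase $\beta$.

In conclusion, the density of states alone fixes all site-averaged transport exponents of linearly repetitive chains and of the critical Harper model of bounded type, through $\beta_p=D_{1-p}$. The golden-mean Harper model has $\beta=1/2$ exactly, whereas $\beta=D_2^\psi/d$ is not an identity for Fibonacci lattices. Our constant $d_0$ is small, so the failure is proved only at large $u$. We have not computed $D_2^\psi$ for the Harper model, nor decided whether the weaker relation $\beta\le D_2^\psi/d$ holds for Fibonacci lattices at every coupling.

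\end{document}
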